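\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\obj}{\operatorname{obj}}
\newcommand{\sur}{\operatorname{sur}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{The Approximation Threshold for Correlation Clustering\\ in Constant Rounds Is 4/3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well correlation clustering on complete graphs can be approximated in a constant number of parallel rounds. For every $\eps>0$, we give a $(4/3+\eps)$-approximation that takes constant time on a CRCW PRAM, constant rounds in the sublinear-memory MPC model with linear total memory, and constant rounds in CONGEST with a constant number of shared random bits.

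No ratio below $4/3$ can be achieved that fast. Such a ratio is impossible in $o(\log n)$ LOCAL rounds, in $o(\log\log\log n)$ time on a CRCW PRAM with polynomially many processors, and, under the 1-vs-2 cycles conjecture, in $o(\log\log n)$ MPC rounds. The MPC bound does not assume component stability. Azizeddin and Kipouridis \cite{AK26} recently went below $4/3$ in polynomial time, so constant parallel time provably costs approximation quality.

Our algorithm uses the inequalities behind their sequential $4/3$ rounding of the cluster LP. We show that in a bounded-degree graph, a constant fraction of the remaining vertices can always advance the rounding. We then reduce arbitrary degrees to bounded ones. The PRAM and MPC lower bounds hide a product of permutations inside a lift of an expander.
\end{abstract}

\section{Introduction}

In correlation clustering \cite{BBC04}, each pair among $n$ vertices is labeled positive or negative. We write $G=(V,E)$ for the graph of positive pairs and $m=|E|$. A clustering is a partition of $V$. Its cost is the number of positive pairs that it separates plus the number of negative pairs that it joins, and $\OPT$ is the minimum cost. The problem models tasks such as deduplication and community detection, where the number of clusters is not known in advance.

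The best polynomial-time ratio has fallen from $2.5$ \cite{ACN08} to $2.06$ \cite{CMSY15}, $1.994+\eps$ \cite{CLN22}, $1.73+\eps$ \cite{CLLN23}, $1.485+\eps$ \cite{CCL24} and $1.3865+\eps$ \cite{GS26}. The last two results round the \emph{cluster LP}, whose integrality gap is at least $4/3$ \cite{CCL24}. Very recently, Azizeddin and Kipouridis \cite{AK26} rounded this LP within exactly $4/3$. They also reached $4/3-10^{-63}$ by adding a semidefinite program.

Parallel algorithms have lagged behind (Table~\ref{tab}). Cao, Huang and Su \cite{CHS24} were the first to go below $3$ in polylogarithmic depth. They pointed to the remaining gap with sequential algorithms, and asked for ratios below $3$ in CONGEST and in MPC with nearly linear total memory. For MPC, a ratio of $1.875+\eps$ was then obtained in constant rounds \cite{CLP24}, and so was a fractional solution of the cluster LP \cite{CCL25}. We know of no earlier low-round CONGEST algorithm with ratio below $3$, and of no earlier round lower bound for approximating the problem.

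\begin{table}[h]\centering
\begin{tabular}{|l|l|l|l|}\hline
Reference & Ratio & Rounds & Model\\\hline
\cite{CLM21} & $701$ & $O(1)$ & MPC\\
\cite{BCMT22} & $3+\eps$ & $O(1)$ & MPC, LOCAL\\
\cite{CHS24} & $2.4+\eps$ & $\mathrm{polylog}\,n$ & PRAM, MPC\\
\cite{CLP24} & $1.875+\eps$ & $O(1)$ & MPC\\\hline
Theorem~\ref{thm:upper} & $4/3+\eps$ & $O(1)$ & PRAM, MPC, CONGEST\\
Theorem~\ref{thm:lower} & $4/3-\eps$ & $O(1)$ is impossible & PRAM, MPC (conditional), LOCAL\\\hline
\end{tabular}
\caption{Parallel correlation clustering for fixed $\eps>0$.}\label{tab}
\end{table}

What is the best ratio achievable in constant rounds, and can it match the best sequential ratio? We answer both questions. The models are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:upper}
For every fixed $\eps>0$, a clustering of expected cost at most $(4/3+\eps)\OPT$ can be computed
\begin{enumerate}[label=(\roman*),itemsep=0pt]
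\item in $O(1)$ CONGEST rounds, using $O(\log(1/\eps))$ shared random bits;
\item in $O(1)$ time on a CRCW PRAM with polynomially many processors;
\item in $O(1)$ MPC rounds with local memory $O(n^\alpha)$, for any fixed $\alpha>0$, and total memory $O(m+n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
For every fixed $\eps>0$, no algorithm guarantees expected cost at most $(4/3-\eps)\OPT$
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item in $o(\log n)$ LOCAL rounds, even with shared randomness;
\item in $o(\log\log\log n)$ time on a CRCW PRAM with polynomially many processors;
\item in $o(\log\log n)$ MPC rounds with local memory $O(n^\alpha)$, for any fixed $\alpha<1$, and polynomial total memory, unless the 1-vs-2 cycles conjecture is false.
\end{enumerate}
This holds even on graphs whose maximum degree is a constant depending on $\eps$.
\end{theorem}

Parts (i) and (ii) of Theorem~\ref{thm:lower} are unconditional. Together with \cite{AK26}, they separate the constant-round ratio from the polynomial-time ratio.

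Theorem~\ref{thm:upper} relies on the analysis in the preprint \cite{AK26}, part of which is computer-assisted. Theorem~\ref{thm:AK} states exactly what we use, and the lower bounds do not depend on it. Our hidden constants grow very quickly with $1/\eps$.

\paragraph{Further Related Work on Parallel Lower Bounds.}
Ghaffari, Kuhn and Uitto \cite{GKU19} transfer LOCAL lower bounds to MPC algorithms that are \emph{component-stable}, meaning that the output on a component does not depend on the other components. This is a real restriction \cite{CDP21}. Azarmehr et al.\ \cite{ABJ24} avoid it for metric spanning trees by renaming the vertices at random, an idea that we also use. Rewiring isomorphic neighborhoods to encode a hard function appears in the locality theorems of Anderson et al.\ \cite{AMSS12}.

\subsection{Technical Challenges}

\paragraph{The Rounding Is Adaptive.}
The usual pivot roundings keep their fractional solution fixed, so many pivots can be processed at once. The rounding of \cite{AK26} changes the solution before every pivot. It moves vertices between fractional clusters until no vertex can gain much, and only then is the next pivot affordable. One move can enable another, so there is no reason for this process to finish in constant rounds. If we stop it early, the hypothesis of the analysis fails.

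\paragraph{Parallel Algorithms Need Not Be Local.}
A PRAM or an MPC algorithm can route messages by vertex names and use information about the whole input. Two graphs with identical local neighborhoods may therefore be easy to tell apart, and the standard distributed argument does not apply.

\subsection{Our Approach}

We work with a slightly more general problem. Each vertex $v$ has an integer \emph{toll} $o_v\ge0$, which it pays unless it is a singleton. We write $\cost_o$ and $\OPT_o$ for costs that include tolls.

\paragraph{Bounded Degrees.}
Call a vertex \emph{active} if the fractional solution can be improved near it, or if an affordable cluster can be removed near it. We prove that a constant fraction of the remaining vertices is always active. The proof builds an auxiliary instance in which gadgets hold the active vertices in place. No vertex can gain in that instance, so the inequality of \cite{AK26} applies to it. Each vertex far from the gadgets contributes a negative amount to the inequality, so there must be many gadgets. This gives the following lemma.

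\begin{lemma}\label{lem:bounded}
For all $D$ and $\xi>0$, there is a local algorithm of constant radius that, on instances with degrees and tolls at most $D$, outputs clusters of bounded size with $\E[\cost_o]\le\frac43\OPT_o+\xi n$.
\end{lemma}

\paragraph{Reducing the Degree.}
For larger degrees, we run Lemma~\ref{lem:bounded} on a random induced subgraph of constant degree. Its output may overfit the sample. We therefore replace the output by a rule that is almost as good on the sample and is described by a tiny part of it. Such a rule must also be good on the whole graph.

\begin{lemma}\label{lem:additive}
For every $\xi>0$, there is a constant-round algorithm that, given an instance and a power of two $\Delta$ that bounds all degrees and tolls, outputs a clustering with $\E[\cost_o]\le\frac43\OPT_o+\xi n\Delta$.
\end{lemma}

An additive error is too large on near-cliques, where the optimum pays almost nothing. Section~\ref{sec:mult} removes the near-cliques. The toll of a remaining vertex records what it would gain by joining one of them.

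\paragraph{Lower Bounds.}
Our hard instances are line graphs, as in the integrality gap of \cite{CCL24}. An algorithm with ratio below $4/3$ must treat the bipartite double cover of an expander differently from two copies of the expander. We pass from one to the other by twisting one edge at a time, so the algorithm must notice some single twist. We then spread that twist over a deep tree, in such a way that locating it amounts to multiplying $k$ given permutations. The graph has the same isomorphism type for all choices of the permutations, which is why component stability is not needed.

\subsection{Open Problems}

Can the number of rounds in Theorem~\ref{thm:upper} be made polynomial in $1/\eps$, and can the shared bits be removed in CONGEST? Is the ratio $4/3$ itself attainable in constant rounds? The LOCAL bound in Theorem~\ref{thm:lower} is tight (Section~\ref{sec:mult}), but we do not know whether $O(\log\log n)$ MPC rounds suffice to go below $4/3$.

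\section{Preliminaries}\label{sec:prelim}

Let $N(v)$ and $d(v)$ be the neighborhood and the degree of $v$ in $G$. Let $e(S)$ be the number of edges inside $S$, and let $\vol(S)=\sum_{v\in S}d(v)$ and $o(S)=\sum_{v\in S}o_v$. Set $\chi_{uv}=1$ for a positive pair and $\chi_{uv}=-1$ for a negative pair, and define
\[
\chi(v,S)=\sum_{u\in S\setminus\{v\}}\chi_{uv},\qquad Q(S)=\sum_{uv\in\binom S2}\chi_{uv}.
\]
A clustering $\mathcal C$ has cost $m-\sum_{C\in\mathcal C}Q(C)$. If $v\in C$ and $\chi(v,C)<0$, then making $v$ a singleton lowers the cost, with or without tolls.

\paragraph{Models.}
In every model, the output is a cluster name for each vertex. In LOCAL, vertices with $O(\log n)$-bit identifiers exchange messages along the edges of $G$ in synchronous rounds. CONGEST limits the messages to $O(\log n)$ bits. In a \emph{local algorithm of radius $R$}, the output at a vertex is a function of its $R$-neighborhood, including identifiers, tolls and a constant number of private random bits per vertex. Our PRAM is a randomized priority CRCW PRAM with $O(\log n)$-bit words.

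In MPC, each machine stores, sends and receives $O(n^\alpha)$ words per round. The \emph{1-vs-2 cycles conjecture} \cite{YV18,GKU19} states that, for every $\alpha<1$, polynomially many machines cannot distinguish an $n$-cycle from two $n/2$-cycles with high probability in $o(\log n)$ rounds.

\paragraph{Fractional Covers.}
A \emph{cover} of a vertex set $W$ gives weights $z_S\ge0$ to the nonempty sets $S\subseteq W$, with $\sum_{S\ni v}z_S=1$ for each $v\in W$. Let $x_{uv}=1-\sum_{S\ni u,v}z_S$. The cluster LP minimizes $\obj(z)=m-\sum_Sz_SQ(S)$ over the covers of $V$. The \emph{restriction} of $z$ to $W'$ replaces each $S$ by $S\cap W'$.

Given functions $b^+$ and $b^-$, let $b_{uv}$ be the one that matches the sign of $uv$. The \emph{budget} of the pair is $b_{uv}(x_{uv})$, and $\Phi(z)$ is the total budget of all pairs in $W$. The \emph{surplus} of $C\subseteq W$ is the budget released by outputting $C$ as a cluster, minus the cost incurred:
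\[
\sur(C)=\sum_{uv\in\binom W2,\ \{u,v\}\cap C\ne\emptyset}\Bigl(b_{uv}(x_{uv})-\mathbf 1[uv\text{ disagrees with the cluster }C]\Bigr).
\]
A cover $z$ is \emph{node-optimal} if, for each $u\in W$, it minimizes $\Phi$ among the covers that have the same restriction to $W\setminus\{u\}$.

\begin{theorem}[Azizeddin and Kipouridis \cite{AK26}]\label{thm:AK}
There are continuously differentiable functions $b^+,b^-:[0,1]\to[0,2]$ and a constant $\lambda_0>0$ such that the following hold on every instance.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item We have $b^+(0)=b^-(1)=0$, $\frac34<(b^+)'<3$ and $-3<(b^-)'<0$. Both derivatives are $6$-Lipschitz.
\item Given a cover $z$ of $V$, give each $S$ an independent exponential clock of rate $z_S$. Until time $\lambda_0$, each set that rings outputs its unclustered vertices as a cluster. Let $W$ be the set of vertices left. In expectation, the cost of the pairs meeting $V\setminus W$, plus $\Phi$ of the restriction of $z$ to $W$, is at most $\frac43\obj(z)$.
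\item If $z$ is a node-optimal cover of $W$, then there are sets $C_w\subseteq W$ with
\[
w\in C_w\subseteq\{w\}\cup N(w)\cup\{v:x_{vw}<1\}\qquad\text{and}\qquad\sum_{w\in W}\sur(C_w)\ge0 .
\]
\end{enumerate}
\end{theorem}

In \cite{AK26}, part (a) is Equation (3.2) with Lemma 3.2, and part (b) is Lemma 4.2 written in continuous time. Part (c) is a special case of their guarantee for one pivot iteration \cite[Sections 2.1 and 4]{AK26}. That guarantee says that the expected surplus, summed over the pivots $w$, is at least $-|W|R$. Here $R$ is the total gain of the single-vertex improvements made before the pivot is chosen. A node-optimal cover admits no such improvement, so $R=0$, and we let $C_w$ be the best outcome for pivot $w$. Their rule never includes a non-neighbor $v$ with $x_{vw}=1$, since otherwise the guarantee would fail on two isolated vertices.

\section{A $4/3$-Approximation Algorithm for Bounded Degrees}\label{sec:bounded}

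This section proves Lemma~\ref{lem:bounded}. The algorithm applies many distant local improvements at once, in the spirit of Nguyen and Onak \cite{NO08}.

\paragraph{Removing the Tolls.}
For each $v$, add a clique $K_v$ of $o_v$ new vertices, all adjacent to $v$ and simulated by $v$. The new optimum is at most $\OPT_o$: merge $K_v$ with $v$ if $v$ is a singleton, and otherwise make $K_v$ its own cluster.

Conversely, take any clustering of the new graph, and suppose that $v$ shares a cluster with another original vertex $u$. For every $w\in K_v$, one of the pairs $vw$ and $uw$ disagrees, and these pairs pay the toll of $v$. So the restriction to the original vertices costs no more. After adjusting $D$ and $\xi$, we may assume that there are no tolls and that $D\ge2$.

\paragraph{Tidy Covers.}
Fix $\beta\in(0,3)$ with $(b^-)'\le-\beta$ on $[0,1]$, and let $B=\lceil D+1+3D/\beta\rceil$. Let $\Gamma(u)$ be the ball of radius $B$ around $u$ in $G$, so $|\Gamma(u)|\le D^{B+1}$. Let $M\ge24D^{B+1}$ be a large integer.

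An \emph{$M$-cover} is a multiset of sets, called \emph{slots}, in which each vertex lies in exactly $M$ slots. Each slot has weight $1/M$. The cover is \emph{tidy} if all slots are connected in $G$ and have at most $B$ vertices.

To tidy an $M$-cover, split each slot into its components, and then split each slot $S$ with $|S|>B$ into singletons. The first step affects only negative pairs, whose budgets fall. The second changes $\Phi$ by at most $\frac{|S|}{2M}\bigl(3D-\beta(|S|-1-D)\bigr)\le0$. So tidying never increases $\Phi$.

\paragraph{Operations.}
The algorithm keeps the set $W$ of unclustered vertices and a tidy $M$-cover $z$ of $W$. There are two operations at a vertex $u\in W$.
\begin{itemize}[itemsep=0pt]
\item A \emph{move} replaces $z$ by a tidy $M$-cover with smaller $\Phi$ that differs from $z$ only in slots contained in $\Gamma(u)$.
\item A \emph{peel} outputs a nonempty cluster $C\subseteq W\cap\Gamma(u)$ with $\sur(C)\ge0$. It then restricts $z$ to $W\setminus C$ and tidies it.
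\end{itemize}
The vertex $u$ is \emph{active} if some operation at $u$ exists. Each surplus and each change of $\Phi$ considered here is a sum of boundedly many terms from a finite set. Hence there is a constant $\gamma=\gamma(D,M)>0$ such that every move lowers $\Phi$ by at least $\gamma$, and every $C\subseteq W\cap\Gamma(u)$ of negative surplus has $\sur(C)\le-\gamma$.

\begin{algorithm}[ht]
\caption{The algorithm for maximum degree $D$.}\label{alg:bounded}
\begin{algorithmic}[1]
\State Compute a tidy $M$-cover $z$ of $V$ with $\obj(z)\le\OPT+\xi n/4$.\label{ln:lp}
\State Run the clocks of Theorem~\ref{thm:AK}(b). Restrict $z$ to the remaining set $W$ and tidy it.\label{ln:clock}
\For{$I$ iterations, where $I$ is a large constant}
\State Every vertex tosses a fair coin.
\State Every active vertex whose coin is the only head within distance $4B$ performs an operation.
\EndFor
\State Output the vertices of $W$ as singletons.
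\end{algorithmic}
\end{algorithm}

\subsection{Stability of Inactive Vertices}

Moves keep the weights discrete, whereas node-optimality allows real weights. Let $z$ be an $M$-cover. Any cover with the same restriction to $W\setminus\{u\}$ can be described by a \emph{reassignment} of $u$, which consists of numbers $\pi_S\in[0,1]$ with $\sum_S\pi_S\le M$. Here $\pi_S$ is the fraction of slot $S$ that now contains $u$, and the remaining weight of $u$ goes to $\{u\}$. The pairs at $u$ then have total budget
\[
\Phi_u(\pi)=\sum_{v\in W\setminus\{u\}}b_{uv}\Bigl(1-\frac1M\sum_{S\ni v}\pi_S\Bigr).
\]
Let $\Phi_u$ be their budget in $z$. The \emph{displaced weight} is $\mu=\frac1M\sum_{S\ni u}(1-\pi_S)$. Since $u$ lies in $M$ slots,
\begin{equation}\label{eq:mu}
\frac1M\sum_{S\not\ni u}\pi_S\le\mu .
\end{equation}

\begin{lemma}\label{lem:stable}
If $u$ is inactive, then $\Phi_u(\pi)\ge\Phi_u-\mu/4$ for every reassignment $\pi$ of $u$.
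\end{lemma}
\begin{proof}
Set $\pi_S=0$ on the slots that contain neither $u$ nor a neighbor of $u$. This preserves $\mu$ and does not increase $\Phi_u(\pi)$. All other slots lie in $\Gamma(u)$.

Dependent rounding \cite{Sri01} gives a random $0/1$ vector $\hat\pi$ with mean $\pi$, sum at most $M$, and nonpositive covariances. For each $v$, the variance of $\frac1M\sum_{S\ni v}\hat\pi_S$ is at most $M^{-2}\sum_S\pi_S(1-\pi_S)\le2\mu/M$ by \eqref{eq:mu}. It is zero if $v\notin\Gamma(u)$. The derivatives of $b^\pm$ are $6$-Lipschitz, so
\[
\E[\Phi_u(\hat\pi)]\le\Phi_u(\pi)+3|\Gamma(u)|\cdot\frac{2\mu}M\le\Phi_u(\pi)+\frac\mu4 .
\]
Each outcome $\hat\pi$ defines an $M$-cover. If $\Phi_u(\hat\pi)<\Phi_u$, then tidying this cover gives a move at $u$. Hence $\Phi_u(\hat\pi)\ge\Phi_u$ always.
\end{proof}

\subsection{Density of Active Vertices}

\begin{lemma}\label{lem:dense}
There is a constant $c=c(D,M)>0$ such that, for every $W$ and every tidy $M$-cover of $W$, at least $c|W|$ vertices are active.
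\end{lemma}
\begin{proof}
Let $A$ be the set of active vertices and let $q=16B$. Starting from $G[W]$ and $z$, we build a graph $G^*$ with an $M$-cover $z^*$.
\begin{enumerate}[itemsep=0pt]
\item Replace each vertex by two adjacent \emph{twins}, which inherit its adjacencies and its slots.
\item To each slot that contained an active vertex, add $q$ new vertices called \emph{pins}. Make each pin adjacent to all other members of that slot.
\item Take $q$ disjoint copies of the result. For each pin, join its $q$ copies into a clique, called a \emph{column}, and add $M-1$ slots equal to this column.
\end{enumerate}

\emph{The cover $z^*$ is node-optimal.}
Consider a reassignment $\pi$ of a vertex $a$ of $G^*$, with displaced weight $\mu$. By the mean value theorem, the budget of a pair $av$ changes by $\kappa_v$ times the change in $x_{av}$. Here $\kappa_v\in(\frac34,3)$ if $v$ is a neighbor of $a$, and $\kappa_v\in(-3,-\beta]$ otherwise. For a set $J$ of vertices other than $a$, let $\kappa_J(S)=\sum_{v\in S\cap J}\kappa_v$. The pairs between $a$ and $J$ change their total budget by
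\[
\frac1M\sum_{S\ni a}(1-\pi_S)\,\kappa_J(S)-\frac1M\sum_{S\not\ni a}\pi_S\,\kappa_J(S).
\]
By \eqref{eq:mu}, this is nonnegative if some $t\ge0$ satisfies
\begin{equation}\label{eq:crit}
\kappa_J(S)\ge t\ \text{ for all slots }S\ni a,\qquad \kappa_J(S)\le t\ \text{ for all slots }S\not\ni a .
\end{equation}

Suppose first that $a$ is a pin or a twin of an active vertex. Let $J$ contain all other vertices, and let $t=6B$. A slot without $a$ contains at most $2B$ neighbors of $a$, so it has $\kappa_J(S)\le6B$. If $a$ is a pin, each of its slots is a clique on at least $q$ vertices, so $\kappa_J(S)\ge\frac34(q-1)\ge6B$. If $a$ is a twin, each of its slots contains $q$ adjacent pins and at most $2B$ other vertices, so $\kappa_J(S)\ge\frac34q-6B=6B$. Thus \eqref{eq:crit} holds.

Now suppose that $a$ is a twin of an inactive vertex $u$. We split the pairs at $a$ into four groups.
\begin{itemize}[itemsep=0pt]
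\item Let $J$ be the set of all pins. The pins in the slots of $a$ are neighbors of $a$. A column contains at most one neighbor of $a$, so it has $\kappa_J(S)\le3-\beta(q-1)\le0$. The pins in all other slots are non-neighbors. So \eqref{eq:crit} holds with $t=0$.
\item The pairs with twins in other copies have budget $0$, which cannot fall.
\item The pair with the other twin of $u$ in the same copy goes from budget $0$ to $b^+(\mu)\ge\frac34\mu$.
\item The pairs with the remaining twins in the same copy change by $2(\Phi_u(\pi')-\Phi_u)$, where $\pi'$ is $\pi$ restricted to the slots of that copy. Since $\pi'$ also has displaced weight $\mu$, this is at least $-\mu/2$ by Lemma~\ref{lem:stable}.
\end{itemize}
The total change is again nonnegative, so $z^*$ is node-optimal.

\emph{Counting.}
Theorem~\ref{thm:AK}(c) gives sets $C_a$ with $\sum_a\sur^*(C_a)\ge0$, where $\sur^*$ is the surplus in $G^*$. Each vertex of $G^*$ has boundedly many neighbors and shares slots with boundedly many vertices. Hence $\sur^*(C_a)\le O(1)$ for all $a$, with a constant that depends on $D$ and $M$.

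Call $u\in W$ \emph{far} if its distance from $A$ in $G$ exceeds $2B$, and let $a$ be a twin of a far vertex $u$. No vertex of $\Gamma(u)$ shares a slot with an active vertex. So $C_a$ consists of twins of vertices of $\Gamma(u)$ in the copy of $a$, and pairs that involve a pin or another copy contribute $0$ to $\sur^*(C_a)$. The pair formed by the two twins of one vertex contributes at most $0$.

Choose one twin of each vertex in this copy independently at random, and let $C$ be the set of vertices whose chosen twin is in $C_a$. The remaining pairs contribute exactly $4\,\E[\sur(C)]$. With probability at least $1/2$ the set $C$ contains $u$. Whenever $C$ is nonempty we have $\sur(C)\le-\gamma$, because $u$ is inactive. Therefore $\sur^*(C_a)\le-2\gamma$.

Each copy contains $O(|A|)$ pins and $O(|A|)$ twins of vertices that are not far. The sum over all $a$ is nonnegative, so there are $O(|A|/\gamma)$ far vertices. Hence $|W|=O(|A|)$.
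\end{proof}

\subsection{Cost and Rounds}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
For Line~\ref{ln:lp}, consider the connected sets $S$ with $|S|\le B$ and $Q(S)>0$, and maximize $\sum_Sz_SQ(S)$ subject to $\sum_{S\ni v}z_S\le1$ for all $v$. Optimal clusters are connected and have at most $2D+1\le B$ vertices, so the maximum is at least $m-\OPT$. It is at most $m\le Dn$.

This packing LP has bounded integer coefficients and boundedly many nonzeros in each row and column. It can therefore be solved within any fixed factor above $1$ in constant radius \cite{KMW06}. Round the weights down to multiples of $1/M$, and fill up with singletons. For large $M$, this gives the required cover.

In Line~\ref{ln:clock}, each vertex joins the first of its slots to ring before time $\lambda_0$, if there is one. A large constant number of random bits per slot simulates the clocks with an expected additive error of at most $\xi n/3$. By Theorem~\ref{thm:AK}(b), the cost incurred so far plus $\Phi$ then has expectation at most $\frac43\OPT+2\xi n/3$. No operation increases this quantity.

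An operation at $u$ reads and changes only vertices and slots within distance $2B$ of $u$, so the operations of one iteration do not interfere. By Lemma~\ref{lem:dense}, their expected number is $\Omega(|W|)$. On the other hand, $\Phi$ starts at $O(n)$ and never increases. The whole run therefore contains $O(n/\gamma)$ moves and at most $n$ peels. Since $W$ only shrinks, $\E|W|=O(n/I)$ after $I$ iterations. The final singletons cost at most $D|W|$, which has expectation at most $\xi n/3$ for a large constant $I$.
\end{proof}

\section{Reducing the Degree by Sampling}\label{sec:sample}

This section proves Lemma~\ref{lem:additive}. Replacing a solution gradually by best responses to a sample is an idea from dense Max-Cut \cite{GGR98,MS08}, which has also been used for correlation clustering \cite{CLP24,CCL25}. We combine it with sample compression \cite{LW86}.

Let $\ell$ be a large power of two, and set
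\[
D=\ell^{16},\qquad p=D/\Delta,\qquad\rho=\ell^2/D .
\]
If $\Delta\le D$, Lemma~\ref{lem:bounded} applies directly, so assume $\Delta>D$. In this section, $O(\cdot)$ hides only absolute constants.

\paragraph{Labelings.}
A labeling $h$ gives each vertex a label or $\bot$. Vertices with the same label form a cluster, and vertices with $\bot$ are singletons. A \emph{mixed} labeling $y$ gives $v$ the label $c$ with probability $y_v(c)$, and $\bot$ otherwise. For $X\subseteq V$, define
\begin{align*}
\val(h)&=\sum_c\bigl(Q(h^{-1}(c))-o(h^{-1}(c))\bigr),\\
\val_X(y)&=\sum_c\Bigl(\sum_{uv\in\binom X2}\chi_{uv}\,y_u(c)y_v(c)-p\sum_{v\in X}o_v\,y_v(c)\Bigr).
\end{align*}
The clustering defined by $h$ has $\cost_o\le m-\val(h)$.

\begin{algorithm}[ht]
\caption{The algorithm for degrees and tolls at most $\Delta$.}\label{alg:sample}
\begin{algorithmic}[1]
\State Put each vertex in $X$ independently with probability $p$. Let $X'=\{v\in X:|N(v)\cap X|\le2D\}$.
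\State Apply Lemma~\ref{lem:bounded}, with $\xi=1$, to $G[X']$ with tolls $\lceil po_v\rceil$.
\State While some $v$ in a cluster $C$ has $\chi(v,C)<0$, make $v$ a singleton.\label{ln:clean}
\State Let $h_0$ label each nonsingleton cluster by its smallest vertex, and give $\bot$ to the rest of $X$.
\For{$i=1,\dots,\ell$}
\State On $X$, let $y^{(i-1)}=(1-\frac{i-1}\ell)h_0+\frac1\ell\sum_{1\le j<i}h_j$ and $s_c=\sum_{v\in X}y_v^{(i-1)}(c)$.
\State Each $w\in X'$ independently joins at most one set $Z_c$, joining $Z_c$ with probability $\rho\,y^{(i-1)}_w(c)$.
\State Each \emph{witness} $w\in Z_c$ announces $c$ and $t_c=\max\{|Z_c|,\lceil\rho s_c\rceil\}$ to its neighbors.
\State Each $v\in V$ lets $h_i(v)$ maximize $\hat g_v(c)=(2|N(v)\cap Z_c|-t_c)/\rho-po_v$, where $\hat g_v(\bot)=0$. Ties go to $\bot$, and then to the smallest label.
\EndFor
\State Each $v\in V$ picks $j(v)\in\{1,\dots,\ell\}$ uniformly at random and outputs $h(v)=h_{j(v)}(v)$.
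\end{algorithmic}
\end{algorithm}

\paragraph{Basic Bounds.}
After Line~\ref{ln:clean}, each vertex is adjacent to at least half of the other vertices in its cluster. So the clusters of $h_0$ have diameter at most $2$ and at most $4D+1$ vertices. For $i\ge1$, a vertex with $h_i(v)=c$ is adjacent to more than half of $Z_c$. Counting the edges at $Z_c$ gives
\begin{equation}\label{eq:sizes}
|h_i^{-1}(c)|\le2\Delta,\qquad |h_i^{-1}(c)\cap X|\le4D .
\end{equation}
In particular, $s_c\le4D+1$ and $t_c\le5\ell D$.

For $v\in X$, the degree $d_X(v)=|N(v)\cap X|$ is binomial with mean at most $D$. If it exceeds $2D$, it is at most twice its excess over the mean. Hence
\begin{equation}\label{eq:heavy}
\E\sum_{v\in X\setminus X'}d_X(v)\le2\sqrt D\,pn .
\end{equation}

\subsection{Cost on the Sample}

\begin{lemma}\label{lem:onsample}
$\E[\val_X(h)]\ge p^2\bigl(m-\frac43\OPT_o\bigr)-O(D/\ell)\,pn$.
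\end{lemma}
\begin{proof}
Restricting an optimal clustering to $X'$ shows that the sampled instance has expected optimum at most $p^2\OPT_o+pn$. Also $\E[e(X)]=p^2m$. By Lemma~\ref{lem:bounded} and \eqref{eq:heavy},
\[
\E[\val_X(h_0)]\ge p^2\bigl(m-\tfrac43\OPT_o\bigr)-O(\sqrt D)\,pn .
\]

Consider iteration $i$, and write $y=y^{(i-1)}$. For $v\in X$, let $a_v(c)=\sum_{u\in N(v)\cap X}y_u(c)$. The partial derivative of $\val_X$ with respect to $y_v(c)$ is
\[
g_v(c)=2a_v(c)-s_c+y_v(c)-po_v,
\]
and we set $g_v(\bot)=0$. The next mixed labeling is $y^{(i)}=y+(h_i-h_0)/\ell$. As $\val_X$ is quadratic and both $h_i$ and $h_0$ have at most $4D+1$ vertices of $X$ per label,
\begin{equation}\label{eq:step}
\val_X(y^{(i)})-\val_X(y)\ge\frac1\ell\sum_{v\in X}\bigl(g_v(h_i(v))-g_v(h_0(v))\bigr)-\frac{O(D|X|)}{\ell^2}.
\end{equation}

Let $r_v=\max_c\bigl|\,|N(v)\cap Z_c|/\rho-a_v(c)\bigr|$. Since $t_c/\rho\ge s_c$, every label satisfies
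\[
\hat g_v(c)-g_v(c)\le2r_v,\qquad g_v(c)-\hat g_v(c)\le2r_v+(t_c/\rho-s_c)+1 .
\]
Condition on everything before iteration $i$. The variances of $|N(v)\cap Z_c|/\rho$ sum over $c$ to at most $d_X(v)/\rho$. Their means differ from $a_v(c)$ only because $X\setminus X'$ supplies no witnesses. Thus
\[
\E[r_v]\le\sqrt{d_X(v)/\rho}+|N(v)\cap(X\setminus X')| .
\]
For a fixed label $c$, the mean and variance of $|Z_c|$ are at most $\rho s_c$, so $\E[t_c/\rho-s_c]\le1/\rho+\sqrt{s_c/\rho}=O(D/\ell)$.

We have $\hat g_v(h_i(v))\ge\hat g_v(h_0(v))$. Apply the first inequality to $h_i(v)$ and the second to the fixed label $h_0(v)$. By \eqref{eq:heavy} and $\sqrt{D/\rho}=D/\ell$, the sum in \eqref{eq:step} has overall expectation at least $-O(D/\ell)pn$. So the $\ell$ iterations lose $O(D/\ell)pn$ in total. Finally, the indices $j(v)$ are independent, which gives $\E[\val_X(h)]=\E[\val_X(y^{(\ell)})]$.
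\end{proof}

\subsection{Cost on the Whole Graph}

\begin{lemma}\label{lem:general}
$p^2\,\E[\val(h)]\ge\E[\val_X(h)]-O(D/\ell)\,pn$.
\end{lemma}
\begin{proof}
Fix the indices $j(v)$, which are independent of the rest of the run.

\emph{Transcripts.}
Let $T\subseteq X'$ contain all witnesses. For each witness $w$ that announces the label $h_0(w)$, add to $T$ a path of length at most $2$ inside its cluster from $w$ to the vertex $h_0(w)$. Then $\E|T|\le3\ell\rho\,pn=3\ell^3pn/D$.

Any other witness that announces $c$ is adjacent to an earlier witness that announced $c$. By induction, every witness is within distance $\ell+1$, in $G[T]$, of the vertex that names its label.

The \emph{transcript} $\theta$ of a run consists of $T$ and the announcements of its vertices in each iteration. It determines $h$ on all of $V$. Since $G[T]$ has maximum degree at most $2D$, a given set $T$ occurs in at most $\Lambda^{|T|}$ possible transcripts, where
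\[
\Lambda=\bigl(1+5\ell D\,(2D)^{\ell+2}\bigr)^{\ell}=D^{O(\ell^2)} .
\]

\emph{One transcript.}
Fix a possible transcript $\theta$ with labeling $h$, and let $s=4\ell D$. For any $X\subseteq V$, put $A_c=X\cap h^{-1}(c)$ and
\[
f_\theta(X)=\sum_{c:A_c\ne\emptyset}\Bigl(Q(A_c)\min\{1,s/|A_c|\}-p\,o(A_c)\Bigr).
\]
In a run that produces $\theta$, we have $|A_c|\le s$ by \eqref{eq:sizes}, so $f_\theta(X)=\val_X(h)$.

Let $\bar f_\theta$ be the mean of $f_\theta$ on a fresh sample of rate $p$. Without the minimum, this mean would be $p^2\val(h)$. The minimum changes the term of $c$ by at most $|A_c|(|A_c|-s)_+$. By \eqref{eq:sizes}, $|A_c|$ is binomial with mean at most $s/2$. Conditioning on one member of $A_c$ and using the variance, we get $\E[|A_c|(|A_c|-s)_+]\le p|h^{-1}(c)|\sqrt s$. Therefore
\begin{equation}\label{eq:bias}
|\bar f_\theta-p^2\val(h)|\le\sqrt s\,pn .
\end{equation}

Adding one vertex to $X$ changes $f_\theta$ by at most $L=2s$. Let $\lambda=1/(L\sqrt D)$, and reveal the sample one vertex at a time. The martingale differences of $f_\theta$ are at most $L$ in absolute value and have conditional variance at most $pL^2$. Since $e^u\le1+u+u^2$ for $|u|\le1$, we obtain $\E[e^{\lambda(f_\theta(X)-\bar f_\theta)}]\le e^{pn/D}$. Conditioning on $T\subseteq X$ amounts to replacing $X$ by $X\cup T$, and $\lambda L\le1$. Hence
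\[
\E\bigl[\mathbf 1[T\subseteq X]\,e^{\lambda(f_\theta(X)-\bar f_\theta)}\bigr]\le(ep)^{|T|}e^{pn/D}.
\]

\emph{All transcripts.}
Sum over the possible transcripts to define
\[
\Xi=\sum_\theta\mathbf 1[T\subseteq X]\,(e\Lambda D)^{-|T|}\,e^{\lambda(f_\theta(X)-\bar f_\theta)} .
\]
Then $\E[\Xi]\le e^{pn/D}\sum_{T\subseteq V}(p/D)^{|T|}\le e^{2pn/D}$. The transcript $\theta$ of the actual run contributes one term to $\Xi$. Taking logarithms and applying Jensen's inequality,
\[
\E[f_\theta(X)-\bar f_\theta]\le\frac{2pn/D+\E|T|\ln(e\Lambda D)}\lambda=O(\ell^6\sqrt D\log D)\,pn=O(D/\ell)\,pn .
\]
Together with \eqref{eq:bias}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
Combine Lemmas~\ref{lem:onsample} and~\ref{lem:general}, and divide by $p^2$. This gives $\E[\cost_o]\le\frac43\OPT_o+O(n\Delta/\ell)$, and we choose $\ell$ large enough. Appendix~\ref{sec:impl} implements the algorithm in constant rounds.
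\end{proof}

\section{From Additive to Multiplicative Error}\label{sec:mult}

Setting near-cliques aside is a standard step \cite{CLM21,CLLN23,CCL24}. We give a version in which they affect the rest of the graph only through tolls.

\paragraph{Cores.}
Let $\delta\le1/100$ be a power of $1/2$. Compute a clustering $\mathcal P$ of expected cost at most $4\OPT$ by running parallel Pivot for a constant number of rounds \cite{BCMT22}. Each cluster consists of a center and some of its neighbors. Let $F$ be the set of pairs that disagree with $\mathcal P$, let $F(v)$ be the number of them at $v$, and let $F(P)=\sum_{v\in P}F(v)$.

Call $P\in\mathcal P$ \emph{rigid} if $F(P)\le\delta^3|P|^2$. The \emph{core} of a rigid cluster $P$ is $K=\{v\in P:F(v)\le\delta|P|\}$. To permit approximate counting, we allow either test to reject also when its left side is at least half of its right side.

\paragraph{Tolls.}
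Let $U$ be the set of vertices in no core. For $v\in U$, choose an integer toll $o_v\ge0$ that is at least $\max_K\chi(v,K)-\delta^4d(v)$. If $o_v>0$, we also require a core $K(v)$ with $\chi(v,K(v))\ge o_v$. In particular, $o_v\le|N(v)\setminus U|$.

In this section, $\cost_o$ and $\OPT_o$ refer to $G[U]$ with these tolls. A clustering of $U$ is \emph{completed} by making each core a cluster and adding each singleton $v$ with $o_v>0$ to $K(v)$.

\begin{lemma}\label{lem:cores}
We have $\vol(U)\le6\delta^{-3}|F|$. Moreover, there is a number $c_0\ge0$ such that
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the completion of any clustering $\mathcal A$ of $U$ costs at most $c_0+\cost_o(\mathcal A)+18\delta|F|$;
\item $c_0+\OPT_o\le\OPT+24\delta|F|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in P$ we have $d(v)\le|P|+F(v)$. If $P$ is not rigid, then $|P|^2\le2\delta^{-3}F(P)$. If $P$ is rigid and $v\in P\cap U$, then $|P|\le2F(v)/\delta$. Summing, and using $\sum_vF(v)=2|F|$, gives the bound on $\vol(U)$.

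Let $K$ be the core of $P$, and put $k=|K|$ and $\nu=2\delta k$. Then $|P\setminus K|\le2F(P)/(\delta|P|)\le2\delta^2|P|$. So each vertex of $K$ has at most $\nu$ non-neighbors among the other vertices of $K$, and at most $\nu$ neighbors outside $K$. Let $J_K$ be the set of vertices of $U$ with at least $k/3$ neighbors in $K$. Then
\[
|J_K|\le|P\setminus K|+\frac{3F(P)}k\le\frac{3F(P)}{\delta|P|},\qquad\text{so}\qquad\sum_K|J_K|^2\le18\delta|F| .
\]

Let $c_0$ be the number of disagreements among core vertices when each core is a cluster, plus $\sum_{v\in U}(|N(v)\setminus U|-o_v)$. The pairs between $v\in U$ and the cores cost $|N(v)\setminus U|-\chi(v,K)$ if $v$ joins $K$, and $|N(v)\setminus U|$ if $v$ joins no core. Completion changes a pair inside $U$ only if both ends lie in the same $J_K$. This proves (a).

For (b), fix an optimal clustering of $G$ and a core $K$. Some cluster $C$ contains at least $k-4\nu$ vertices of $K$. Otherwise, pulling out $K$ as a cluster would save more than $\frac k2(4\nu-2\nu)$ on the pairs inside $K$ and lose at most $k\nu$ elsewhere. Next, $|C\setminus K|\le2\nu$, since otherwise splitting $C$ into $C\cap K$ and $C\setminus K$ would lower the cost.

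A vertex $v\in K\setminus C$ in a cluster $C'$ would have $\chi(v,C)\ge k-8\nu>5\nu\ge\chi(v,C')$, and it would gain by moving. Hence $K\subseteq C$. If $C$ met a second core $K'$, it would contain $K'$, and we would get both $|K'|\le4\delta|K|$ and $|K|\le4\delta|K'|$. So $C\setminus K\subseteq U$. Each $v\in C\setminus K$ has $\chi(v,C)\ge0$ and thus $\chi(v,K)\ge-2\nu$, which puts it in $J_K$.

Now let $\mathcal A$ keep the optimal clusters that contain no core, and make all other vertices of $U$ singletons. The accounting used for (a) gives
\[
c_0+\cost_o(\mathcal A)\le\OPT+\sum_K|J_K|^2+\delta^4\vol(U)\le\OPT+24\delta|F| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\eta=\delta^4$. Isolated vertices of $G$ are cores, so each $v\in U$ has $d(v)\ge1$. Take an estimate $\tilde d(v)\in[d(v),2d(v)]$, and call $\lfloor\log_{4/\eta}\tilde d(v)\rfloor$ the \emph{level} of $v$. Group the levels into blocks of $1/\eta$ consecutive levels, with a uniformly random offset. This offset is the only shared randomness. The blocks partition $U$ into classes $U_i$.

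Consider a cluster $S$ of an optimal clustering of $U$ with tolls. Each $v\in S$ has $d(v)\ge(|S|-1)/2$. The vertices with $d(v)>(|S|-1)/\eta$ touch at most $\eta\vol(S)$ edges inside $S$. Any two other vertices of $S$ differ in level by at most $1$, so they lie in different classes with probability at most $\eta$. Splitting all clusters by class therefore costs at most $2\eta\vol(U)$ in expectation. If $m'$ is the number of edges between classes, this shows that
\[
\E\Bigl[m'+\sum_i\OPT_o(G[U_i])\Bigr]\le\OPT_o+2\eta\vol(U).
\]

The upper end of the degree range of $U_i$ is a power of two $\Delta_i$. It bounds the degrees and tolls in $U_i$, and $\Delta_i\le2(4/\eta)^{1/\eta}d(v)$ for all $v\in U_i$. Apply Lemma~\ref{lem:additive} to every $G[U_i]$ in parallel, with $\xi=\frac\eta2(4/\eta)^{-1/\eta}$. The resulting clustering of $U$ has expected cost at most $\frac43\OPT_o+4\eta\vol(U)$.

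By Lemma~\ref{lem:cores}, and since $c_0\ge0$, its completion has expected cost at most $\frac43\OPT+O(\delta)\,\E|F|=(\frac43+O(\delta))\OPT$. Choose $\delta=\Theta(\eps)$. The round and memory bounds are proved in Appendix~\ref{sec:impl}.
\end{proof}

\paragraph{Smaller Ratios in LOCAL.}
In $O(\log n/\eta)$ rounds, one can partition $G[U]$ into parts of diameter $O(\log n/\eta)$ so that each edge is cut with probability $O(\eta)$ \cite{MPX13}. Solving each part optimally and applying Lemma~\ref{lem:cores} gives ratio $1+O(\delta)$. With Theorem~\ref{thm:lower}, the LOCAL complexity is thus $\Theta(\log n)$ for every fixed ratio in $(1,4/3)$.

\section{Lower Bounds for Ratios Below $4/3$}\label{sec:lower}

Fix $\eps\in(0,1/3]$, and choose $d$ such that $d-1$ is a prime congruent to $1$ modulo $4$ and $2/\sqrt d\le\eps/24$. We use the nonbipartite Ramanujan graphs $H$ of \cite{LPS88}. They are $d$-regular, have girth $\Omega(\log|V(H)|)$, and have all nontrivial eigenvalues at most $2\sqrt d$ in absolute value. They exist within a constant factor of every large size. All constants in this section may depend on $\eps$.

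\subsection{Clusterings of Line Graphs}

Let $Y$ be a $d$-regular graph of girth greater than $4d$. Its line graph $L(Y)$ has a vertex for each edge of $Y$, and two such vertices are adjacent if the edges share an endpoint. It has $\binom d2|V(Y)|$ edges.

\begin{lemma}\label{lem:line}
From any clustering of $L(Y)$, one can compute numbers $\phi(y)\in[0,1]$ for $y\in V(Y)$, each by looking only within distance $O(d)$ of $y$, such that
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the clustering costs at least $\binom d2\sum_y(1-\phi(y))$;
\item on every component of $Y$ isomorphic to $H$, the average of $\phi$ is at most $1/3+\eps/24$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the clusters into connected components, which does not increase the cost. A component $C$ is a connected set of $f$ edges of $Y$, and
\[
Q(C)=\sum_y\deg_C(y)(\deg_C(y)-1)-\binom f2 .
\]
If $f>4d$, then $Q(C)\le2f(d-1)-\binom f2<0$. Otherwise $C$ is a tree, and the numbers $\deg_C(y)-1$ sum to $f-1$ over its vertices. If $t$ is its maximum degree, then $Q(C)\le t(f-1)-\binom f2\le\binom t2$.

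For each component with $2\le f\le4d$, take a largest star in it and assign the edges of the star to its center. Break ties by the names of the edges. Let $i(y)$ be the number of edges assigned to $y$, and set $\phi(y)=(i(y)/d)^2$. Then $\sum_CQ(C)\le\sum_y\binom{i(y)}2\le\binom d2\sum_y\phi(y)$, which gives (a).

For (b), let $\psi:[0,1]\to[0,1]$ be the step function that lists the values $i(y)/d$ on $H$ in nonincreasing order. By the eigenvalue bound, a set $A$ of $a|V(H)|$ vertices has $e(A)\ge(da^2/2-a\sqrt d)|V(H)|$. At most $d|A|-e(A)$ edges are assigned to $A$. So at every multiple $a$ of $1/|V(H)|$,
\[
\int_0^a\psi(u)\,du\le\int_0^a\bigl(1-u+1/\sqrt d\bigr)\,du .
\]
The function $\psi$ is a nonnegative combination of the indicators of these intervals. Hence
\[
\int_0^1\psi^2\le\int_0^1\psi(u)(1-u)\,du+\frac1{\sqrt d}\le\frac12\int_0^1\psi^2+\frac16+\frac1{\sqrt d}.
\]
The average of $\phi$ on $H$ is $\int_0^1\psi^2\le1/3+2/\sqrt d$.
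\end{proof}

From now on, suppose that an algorithm has expected ratio $4/3-\eps$. A \emph{run on $Y$} names the vertices of $L(Y)$ by a uniformly random bijection, presents $L(Y)$ in sorted order, runs the algorithm, and computes $\phi$. The distribution of $\phi$ is invariant under isomorphisms of $Y$.

\begin{lemma}\label{lem:yes}
Suppose that at most an $\eps/4$ fraction of the vertices of $Y$ lie in nonbipartite components. Then, in a run on $Y$, the average of $\E[\phi]$ over the bipartite components is at least $1/3+\eps/12$.
\end{lemma}
\begin{proof}
In each bipartite component, use the stars centered on one side as clusters. This shows that $\OPT\le(\frac12+\frac\eps8)\binom d2|V(Y)|$. The algorithm therefore pays at most $(\frac23-\frac\eps3)\binom d2|V(Y)|$ in expectation. By Lemma~\ref{lem:line}(a), the average of $\E[\phi]$ over $V(Y)$ is at least $1/3+\eps/3$. The nonbipartite components contribute at most $\eps/4$ to it.
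\end{proof}

Let $e_1,\dots,e_r$ be the edges of $H$. For $0\le j\le r$, define the lift $H_j$ on $V(H)\times\mathbb Z_2$ as follows. An edge $e_i=yy'$ gives the edges $(y,s)(y',s+1)$ if $i\le j$, in which case we call it \emph{twisted}, and the edges $(y,s)(y',s)$ otherwise. So $H_0$ consists of two copies of $H$, and $H_r$ is bipartite. No lift has smaller girth than $H$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
The graphs $H_0$ and $H_r$ have the same size. If the algorithm takes $o(\log n)$ rounds, then $\phi(y)$ depends only on shared randomness and on a randomly named neighborhood that is the same regular tree in both graphs. So $\E[\phi(y)]$ is the same in both. This contradicts Lemmas~\ref{lem:line}(b) and~\ref{lem:yes}.
\end{proof}

\subsection{A Randomized Reduction from Permutation Products}

The \emph{permutation product problem} gives permutations $\pi_1,\dots,\pi_k$ of $\{1,\dots,N\}$ and asks whether $\pi=\pi_k\circ\dots\circ\pi_1$ fixes $1$. Assume that $H$ has girth greater than $\max\{4d,4k+1\}$.

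Let $Y$ consist of $N$ copies of each $H_j$ with $j<r$, together with $\lceil4rN/\eps\rceil$ copies of $H_r$. Its line graph has $n=\Theta(r^2N)$ vertices. For $x\in V(H)$, let $P(j,x)$ be the expectation of $\frac12(\phi(x,0)+\phi(x,1))$ in a copy of $H_j$, in a run on $Y$. By symmetry, it does not matter which copy we take.

By Lemmas~\ref{lem:line}(b) and~\ref{lem:yes}, the average of $P(r,x)-P(0,x)$ over $x$ is at least $\eps/24$. Hence there are $j<r$ and $x$ with
\begin{equation}\label{eq:gap}
P(j+1,x)-P(j,x)\ge\frac\eps{24r}.
\end{equation}

\begin{lemma}\label{lem:twist}
Fix $j<r$ and $x\in V(H)$. Given $\pi_1,\dots,\pi_k$, one can build a graph $Y'$ isomorphic to $Y$, on a fixed vertex set, in which each edge is determined by at most one table lookup in some $\pi_i$ or $\pi_i^{-1}$. In a run on $Y'$, the average of $\phi$ on two fixed vertices has expectation $P(j+1,x)$ if $\pi(1)=1$, and $P(j,x)$ otherwise.
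\end{lemma}
\begin{proof}
Let $e_{j+1}=ab$. By the girth bound, the balls of radius $2k$ around $a$ and $b$ in $H-e_{j+1}$ are disjoint induced trees. One of them avoids $x$, say the tree rooted at $b$. Give $e_{j+1}$ level $0$ and direct it from $a$ to $b$. Give level $t$ to the tree edges from depth $t-1$ to depth $t$, and direct them away from $b$.

Let $\Omega=\{1,\dots,N\}\times\mathbb Z_2$. Let the $\pi_i$ act on the first coordinate, and let $f$ flip the second coordinate exactly when the first is $1$. Set
\[
(\tau_0,\dots,\tau_{2k})=(\pi_1,\dots,\pi_k,\ f,\ \pi_k^{-1},\dots,\pi_1^{-1}).
\]
For an edge $e$ of $H$, let $\sigma_e$ flip the second coordinate of every element if $e$ is twisted in $H_j$, and let it be the identity otherwise. Each $\sigma_e$ commutes with each $\tau_t$.

We build a lift of $H$ on $V(H)\times\Omega$. An edge $e$ of level $t$ from $y$ to $y'$ joins $(y,\omega)$ to $(y',\tau_t\sigma_e\omega)$ for all $\omega\in\Omega$. An edge $e=yy'$ without a level joins $(y,\omega)$ to $(y',\sigma_e\omega)$.

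To identify this lift, rename each vertex $(y,\omega)$ with $y$ at depth $t<2k$ in the tree as $(y,\tau_{2k}\cdots\tau_{t+1}\omega)$. This renaming is used only in the analysis. After it, every edge $e\ne e_{j+1}$ carries just $\sigma_e$, while $e_{j+1}$ carries
\[
\tau_{2k}\cdots\tau_0=\pi^{-1}f\pi .
\]
This permutation preserves the first coordinate, and it flips the second exactly when the first is $\pi^{-1}(1)$. So the lift consists of $N$ disjoint graphs, indexed by the first coordinate. The one with index $\pi^{-1}(1)$ is $H_{j+1}$, and the other $N-1$ are $H_j$.

Add the remaining copies of the graphs $H_i$ that make up $Y$. The result $Y'$ is isomorphic to $Y$ for every input. The two vertices $(x,1,0)$ and $(x,1,1)$ were not renamed. They are the two lifts of $x$ in a copy of $H_{j+1}$ if $\pi(1)=1$, and in a copy of $H_j$ otherwise. Invariance under isomorphisms finishes the proof.
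\end{proof}

By \eqref{eq:gap} and Hoeffding's inequality, $O(r^2\log N)$ independent runs on $Y'$ decide whether $\pi(1)=1$ with error $N^{-c}$, for any constant $c$. These runs can be done in parallel.

For the PRAM we use the following result of Rossman \cite{Ros18}, as restated in \cite[Theorem 1.1]{Ros24}. For $k\le\log\log N$, unbounded fan-in formulas of depth $\log N/(\log\log N)^{O(1)}$ need size $N^{\Omega(\log k)}$ to solve the permutation product problem, where the permutations are given as matrices.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Let the algorithm take time $t$. Choose $k=\lfloor\log\log N\rfloor$ and $H$ with $r=2^{O(k)}=\mathrm{polylog}\,N$ edges. Hardwire $j$, $x$, and the midpoint of the two values in \eqref{eq:gap}.

Once the names and the coins are fixed, one run on $Y'$ is computed by a polynomial-size circuit of depth $O(t+1)$. Indeed, the PRAM is simulated as in \cite{SV84}, and both the construction of $L(Y')$ and the computation of $\phi$ have constant depth because the degrees are bounded. The values of $\phi$ come from a fixed finite set. So averaging polylogarithmically many runs and comparing with the midpoint takes constant depth and polynomial size. The randomness can be removed with constant additional depth \cite{AB84}.

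Unfolding the resulting circuit gives a formula of depth $O(t+1)$ and size $N^{O(t+1)}$. By Rossman's bound, $t+1=\Omega(\log k)=\Omega(\log\log\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(iii)]
Let the algorithm take $t=o(\log\log n)$ rounds. Choose $H$ with $r=\Theta(N^c)$ edges, where $0<c<\alpha$ and $(1+2c)\alpha<1$. Then we can take $k=\Theta(\log N)$, the graph $H$ fits on one machine, and the local memory $O(n^\alpha)$ is $N^{1-\Omega(1)}$.

Polynomially many parallel runs on $Y$ estimate all the values $P(j,x)$ within $\eps/(200r)$ with high probability. This yields a pair $(j,x)$ with gap $\Omega(1/r)$ and a threshold that separates its two values. Building $Y'$, naming its edges and computing $\phi$ take $O(1)$ rounds by sorting.

Composing $\pi_1$ and $\pi_k$ with transpositions turns the test $\pi(1)=1$ into the test $\pi(i)=i'$, and we run all $N^2$ tests in parallel. So a product of at most $k$ permutations can be computed with high probability in $O(t+1)$ rounds and polynomial total memory.

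Now take an instance of 1-vs-2 cycles on $n_0$ vertices. Let $\pi$ be the permutation of its $N=2n_0$ arcs that maps each arc to the next one in the same direction. There are two cycles if and only if $\pi^{n_0/2}$ is the identity. By writing the exponent in base $k$, we compute this power with $O(\log N/\log k)$ products of at most $k$ factors. This takes $O((t+1)\log N/\log\log N)=o(\log n_0)$ rounds, which refutes the conjecture.
\end{proof}

\appendix
\section{Implementation in CONGEST, MPC and the PRAM}\label{sec:impl}

We check that each step takes constant time in each model.

\paragraph{CONGEST.}
A round of parallel Pivot compares the $O(\log n)$-bit random ranks of neighbors. The center of a cluster $P\in\mathcal P$ is adjacent to all its members. It can therefore compute and announce $|P|$, $F(P)$ and $|K|$, using $F(v)=d(v)+|P|-1-2|N(v)\cap P|$. Each $v\in U$ obtains its toll from the core names and core sizes of its neighbors. It obtains its class from its degree and the shared offset.

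The graph $G[X']$ in Algorithm~\ref{alg:sample} has bounded degree, so its balls of constant radius consist of $O(1)$ words and can be collected in $O(1)$ rounds. This implements Algorithm~\ref{alg:bounded} and the computation of $h_0$. A vertex $v\in X$ with $y_v^{(i-1)}(c)>0$ either lies in the cluster $c$ of $h_0$ or is adjacent to an earlier witness for $c$. Each witness records the labels of its at most $2D$ neighbors in $X$, and it lies within distance $\ell+1$ of $c$ in $G[X']$. Collecting balls in $G[X']$ thus gives $s_c$ and $t_c$ as well. An announcement has $O(1)$ words, and a vertex computes $h_i(v)$ from the announcements it hears. Labels that it does not hear have $\hat g_v(c)\le0$ and can be ignored.

\paragraph{MPC.}
In the implementation above, each vertex keeps $O(1)$ words and sends $O(1)$ words along each edge per round. It processes the incoming messages by sums, minima and maxima, possibly grouped by a core name or a label. Each such round is a constant number of sorts and prefix computations on $O(m+n)$ records. These take $O(1)$ rounds with linear total memory \cite{GSZ11}.

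\paragraph{CRCW PRAM.}
With polynomially many processors, minima and maxima take constant time. Repeating this a constant number of times lists the neighbors of each vertex in a bounded-degree subgraph, and decides membership in $X'$. The counts $|N(v)\cap Z_c|$ are bounded by a constant, so they can be found in the same way.

The only other counts are $d(v)$, $|P|$, $F(v)$, $F(P)$, $|K|$ and $|N(v)\cap K|$. Each is the number of pairs or vertices with a property that can be tested in constant time. So each can be approximated within any fixed factor above $1$ in constant time \cite{Ajt93}. Section~\ref{sec:mult} allows this error in the degrees and in the two tests. It also suffices for the tolls, since only cores with $|K|<2d(v)$ can have $\chi(v,K)>0$.

\end{document}
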